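\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Bord}{\operatorname{Bord}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}

\title{A Teleman theorem in higher even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

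\begin{document}

\begin{abstract}
We determine the characteristic classes that a semisimple family topological field theory of even dimension $d\ge4$, in characteristic zero, assigns to bundles of manifolds. On a bundle with connected fibre and non-empty trivialized boundary, the value of the theory is its value on the fibre times the exponential of a universal linear combination of generalized Miller--Morita--Mumford classes. The corresponding formula holds for closed fibres if the bundle has a section or the Euler characteristic is non-zero. This extends Teleman's theorem for surface bundles, with no condition on the fundamental group or the higher homotopy groups of the fibre. The proof uses the finite dimensionality of state spaces, and the stable moduli spaces of Galatius and Randal-Williams in all even dimensions up to $d$, to replace a bundle by a linear combination of bundles whose fibres have finite tangential type. As an application we show that semisimple four-dimensional theories cannot distinguish such bundles of closed manifolds when they are fibrewise homeomorphic, and that they vanish on Watanabe's exotic families of discs.
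\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Teleman's classification of semisimple two-dimensional field theories~\cite{Teleman} underlies much of what is known about cohomology classes on moduli spaces of curves. Among its consequences are Givental's formula for higher-genus Gromov--Witten invariants~\cite{Givental}, Pixton's tautological relations~\cite{PPZ}, and the computation of the Chern character of the Verlinde bundle~\cite{MOPPZ}. The theories in question are \emph{family} field theories. They assign a vector to each surface, as in Atiyah's axioms, and more generally a vector-valued cohomology class to each bundle of surfaces. The heart of the classification is a formula for a bundle $E\to B$ of genus-$g$ surfaces with one trivialized boundary circle:
\begin{equation}\label{eq:Teleman}
Z(E)=\exp\Big(\sum_{i>0}c_i\,\kappa_i(E)\Big)\cdot h^g .
\end{equation}
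Here $\kappa_i$ are the Miller--Morita--Mumford classes, $h$ is the value of the theory on the one-holed torus, and the $c_i$ are elements of the Frobenius algebra $Z(S^1)$ which do not depend on $E$. So a semisimple theory sees only a small and well understood part of the cohomology of the mapping class group. Without semisimplicity, field theories can take non-tautological values~\cite{PZ}.

A family field theory makes sense in any dimension $d$. It is a symmetric monoidal functor on the bordism $\infty$-category~\cite{Lurie}, and it produces cohomology classes on the space $B\Diff_\partial(W)$ for every $d$-manifold $W$. These spaces have a great deal of cohomology. In dimension four, configuration space integrals~\cite{Watanabe} and gauge theory~\cite{Konno} detect smooth bundles that are topologically trivial. Which classes can a semisimple field theory produce? For a single manifold, Reutter~\cite{Reutter} and Reutter--Schommer-Pries~\cite{RSP} showed that semisimple theories in even dimensions depend only on the stable diffeomorphism type. For bundles, the answer has been known in dimension two and for invertible theories~\cite{GMTW,SP}.

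The two ingredients of Teleman's proof of \eqref{eq:Teleman} are the invertibility of $h$ and the Madsen--Weiss theorem~\cite{MW}, and both have counterparts in higher even dimensions~\cite{Reutter,RSP,GRW}. These are not enough. In dimension $2n\ge4$ the stable cohomology of $B\Diff_\partial(W)$ depends on the homotopy type of $W$ below the middle dimension, and it is in general much larger than the ring of $\kappa$-classes. For instance it receives a map from the cohomology of $\Aut(\pi_1W)$. In this paper we show that a semisimple theory sees none of these extra classes. Our results are as follows.

\medskip\noindent
{\bf The Exponential Formula.}
Let $\kk$ be a field of characteristic zero, and let $R$ be an $E_\infty$-algebra over $\kk$ whose homotopy groups are finite dimensional. The main example is $R=\kk[u^{\pm1}]$ with $\deg u=2$, whose modules are $\mathbb Z/2$-graded complexes. Let $Z\colon\Bord_d\to\Mod_R$ be an oriented family field theory, and let $A=\pi_*Z(S^{d-1})$ be its graded algebra of local operators. We call $Z$ semisimple if its fusion algebras are semisimple (Definition~\ref{def:semisimple}); in dimension four this is Reutter's condition. For $x\in H^*(BSO(d))$, write $\kappa_x(E)$ for the integral of $x$ along the fibres of $E$.

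\begin{theorem}[see Theorem~\ref{thm:main} and Corollary~\ref{cor:boundary}]\label{thm:intro}
Let $Z$ be a semisimple family field theory of even dimension $d\ge4$. There is a unique element
\[
c\in\prod_{i>0}H^{d+i}(BSO(d);\kk)\otimes A_i
\]
such that
\[
Z(E)=\exp\big(\kappa_c(E)\big)\cdot Z(W)
\]
for every bundle $E\to B$ of compact oriented $d$-manifolds with connected fibre $W$ and non-empty trivialized boundary.
\end{theorem}

\medskip\noindent
{\bf Closed Manifolds.}
Write $W^\circ$ for the complement of an open disc in $W$, and $\tr\colon A\to\pi_*R$ for the map given by the disc.

\begin{theorem}[see Theorem~\ref{thm:closed}]
Let $Z$ and $c$ be as above, and let $E\to B$ be a bundle with closed connected fibre $W$. If $E$ has a section or $\chi(W)\neq0$, then
\[
Z(E)=\tr\big(\exp(\kappa_c(E))\cdot Z(W^\circ)\big).
\]
\end{theorem}

When $A=\pi_*R$ this reads $Z(E)=Z(W)\exp\kappa_c(E)$. In that case every series $c$ occurs (Proposition~\ref{prop:realize}), so there are no further constraints.

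\medskip\noindent
{\bf Reduction to Finite Tangential Type.}
Set $d=2n$. Say that a manifold is $(n-1)$-finite if the homotopy groups of its frame bundle are finite in degrees less than $n$. For $d=4$ this means that the fundamental group is finite. The main step in the proof is the following.

\begin{theorem}[see Theorem~\ref{thm:reduction}]
Let $Z$ and $E$ be as in Theorem~\ref{thm:intro}. After pulling back along a map which is injective on rational cohomology, $Z(E)$ is a $\kk$-linear combination of classes $Z(E_j)$, where each $E_j$ has $(n-1)$-finite fibre and the same $\kappa$-classes as $E$.
\end{theorem}

\medskip\noindent
{\bf Exotic Families.}
Reutter proved that semisimple theories do not distinguish homeomorphic closed oriented $4$-manifolds. We extend this to families.

\begin{theorem}[see Theorem~\ref{thm:topological} and Corollary~\ref{cor:discs}]
Let $Z$ be a semisimple family field theory of dimension four. Let $E$ be a bundle of closed connected $4$-manifolds which has a section or whose fibre has non-zero Euler characteristic. Then $Z(E)$ depends only on the underlying oriented topological bundle. Moreover the class defined by $Z$ on $B\Diff_\partial(D^4)$ vanishes in positive degrees.
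\end{theorem}

\section*{Relation to Other Work}

The idea of passing to stable moduli spaces and then showing that the resulting class is group-like is Teleman's~\cite{Teleman}. The link between semisimplicity and the invertibility of $Z(S^n\times S^n)$ is due to Reutter~\cite{Reutter} and Reutter--Schommer-Pries~\cite{RSP}. The latter authors also singled out the manifolds of finite tangential type, and showed that semisimple theories distinguish them up to stable diffeomorphism. Our main tool from manifold topology is a theorem of Galatius and Randal-Williams~\cite{GRW}, recalled as Theorem~\ref{thm:GRW} below.

Linear combinations of manifolds with a common boundary were used to bound the strength of unitary theories in~\cite{FKNSWW,KT}. Our use of finite dimensionality in \S\ref{sec:point} is in the spirit of the finite-rank connection matrices of Freedman--Lov\'asz--Schrijver~\cite{FLS}. Recently Gripaios--Randal-Williams~\cite{GripaiosRW} and Novey~\cite{Novey} have found further limits on what field theories detect. These results concern individual manifolds. We know of no earlier result which determines the positive-degree classes of non-invertible theories above dimension two.

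\section*{Plan of the Paper}

We fix notation in \S\ref{sec:notation}. The reduction to finite tangential type is sketched in \S\ref{sec:motivation} and proved in \S\ref{sec:reduction}. In \S\ref{sec:formula} we deduce the exponential formula, and in \S\ref{sec:exotic} we apply it to exotic families.

\section{Notation for Bundles and Field Theories}\label{sec:notation}

Throughout $d=2n\ge4$. Manifolds are smooth, compact and oriented, and cohomology has coefficients in $\kk$ unless we say otherwise. A map is \emph{$m$-connected} if it is bijective on $\pi_i$ for $i<m$ and surjective on $\pi_m$. A space is \emph{$\pi$-finite} if it has finitely many components, each with finitely many non-trivial homotopy groups, all of them finite.

\subsection{Manifold Bundles}\label{sec:bundles}

A \emph{base} is a finite connected CW complex $B$ with a base point $b_0$. A \emph{bundle} is a fibre bundle over a base whose structure group consists of orientation-preserving diffeomorphisms. ``The fibre'' means the fibre over $b_0$.

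\begin{definition}[base change]
A \emph{base change} is a pointed map of bases $B'\to B$ which is surjective on rational homology.
\end{definition}

Base changes can be composed, they do not alter the fibre, and an identity in $H^*(B)$ can be checked after a base change. We use the same letter for a bundle and its pullback.

If $T$ is any connected pointed space and $T\to B$ is a pointed map which is surjective on rational homology, then some base change factors through $T$, because $H_*(B;\mathbb Q)$ is finite dimensional. We use this in two cases. The first is when $T\to B$ has acyclic homotopy fibres. The second is when $T$ is a component of the total space of a fibration over $B$ with $\pi$-finite fibres. In the second case $T\to B$ is a map with rationally acyclic homotopy fibres followed by a finite covering.

\begin{definition}[based bundle]
Let $P$ be a closed $(d-1)$-manifold, possibly empty. A \emph{based bundle with boundary $P$} is a bundle $E\to B$ of connected $d$-manifolds, with a trivialization $\partial E=B\times P$ and an orientation-preserving fibrewise embedding of $B\times D^d$ in the interior. We write $E^\circ$ for the complement of the open disc.
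\end{definition}

Let $E$ and $E'$ be based bundles over $B$, and suppose that $E$ has closed fibres. Their connected sum $E\#E'$ is the based bundle for which $(E\#E')^\circ$ is obtained by gluing $E^\circ$ and $E'^\circ$ to two legs of a $d$-dimensional pair of pants. We write $E\#g(S^n\times S^n)$ for the connected sum with $g$ constant copies of $S^n\times S^n$.

\subsection{The $\kappa$-Classes}

Let $\pi\colon E\to B$ be a bundle of closed $d$-manifolds with vertical tangent bundle $T_\pi$. For $i>0$ and $x\in H^{d+i}(BSO(d))$, set
\[
\kappa_x(E)=\pi_!\,x(T_\pi)\in H^i(B).
\]
If $E$ has trivialized boundary, we first close up the fibres with a constant manifold. The classes $\kappa_x$ are pulled back, along the Pontryagin--Thom map, from primitive classes of positive degree on $\Omega^\infty MTSO(d)$~\cite{GMTW}. Such classes are invariant under translation. Hence $\kappa_x(E)$ does not depend on the constant manifold used, and
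\begin{equation}\label{eq:additive}
\kappa_x(E\#E')=\kappa_x(E)+\kappa_x(E').
\end{equation}
We write $\kappa(E)=\kappa(E')$ if $\kappa_x(E)=\kappa_x(E')$ for all such $x$.

Let $\Lambda$ be the graded polynomial algebra on symbols $\kappa_x$, where $x$ runs over a homogeneous basis of $H^{>d}(BSO(d))$. It is concentrated in even degrees. We make it a Hopf algebra, with coproduct $\Delta$ and counit $\epsilon$, by declaring the $\kappa_x$ primitive. For a graded vector space $M$ put
\[
\Lambda\langle M\rangle=\prod_{i\ge0}\Lambda^i\otimes M_i .
\]
An element $f\in\Lambda\langle M\rangle$ can be evaluated on a bundle, giving $f(E)\in\prod_iH^i(B;M_i)$.

\subsection{Family Field Theories}

Let $\Bord_d$ be the symmetric monoidal $\infty$-category whose objects are closed $(d-1)$-manifolds and whose mapping spaces are disjoint unions of the spaces $B\Diff_\partial(W)$, for bordisms $W$. Let $R$ be as in the Introduction.

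\begin{definition}
A \emph{family field theory} is a symmetric monoidal functor $Z\colon\Bord_d\to\Mod_R$.
\end{definition}

Each $Z(Y)$ is dualizable, so it is a retract of a finite cell $R$-module. Therefore
\[
V(Y):=\pi_0Z(Y)
\]
is a finite-dimensional vector space over $\kk$. A $d$-manifold $N$ gives a vector $Z(N)\in V(\partial N)$.

A bundle $Y\to B$ of closed $(d-1)$-manifolds gives a local system $Z(Y)$ of $R$-modules on $B$, in the $\infty$-categorical sense. A bundle $E\to B$ of $d$-manifolds gives an element $Z(E)\in\pi_0\Gamma(B;Z(\partial E))$, compatibly with pullback and with gluing. When $\partial E=B\times P$ we have
\[
Z(E)\in\prod_iH^i\big(B;\pi_iZ(P)\big),
\]
since we work over a field. A bundle of bordisms from $Y$ to $Y$ gives an element of the $\kk$-algebra $\pi_0\Gamma(B;\End Z(Y))$, and $Y\times[0,1]$ gives the identity.

\begin{lemma}\label{lem:nilpotent}
An element $e\in\pi_0\Gamma(B;\End Z(Y))$ whose restriction to $b_0$ is zero is nilpotent.
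\end{lemma}

\begin{proof}
Cover $B$ by finitely many open sets $U_1,\dots,U_r$ whose inclusions are null-homotopic. As $B$ is connected, $e$ restricts to zero on each $U_i$, so it lifts to a section relative to $U_i$. The product of these lifts is a section relative to $\bigcup U_i=B$. Thus $e^r=0$.
\end{proof}

The pair of pants makes $A=\pi_*Z(S^{d-1})$ a graded commutative algebra with unit $Z(D^d)$. If $P$ is non-empty, then removing a disc from a chosen component of $P\times[0,1]$ makes $\pi_*Z(P)$ an $A$-module. For connected $N$ with boundary $P$, the element $a\cdot Z(N)$ is obtained by inserting $a$ at any disc in $N$, and so does not depend on the chosen component. We write
\[
M(P)=\pi_*Z(S^{d-1}\sqcup P),
\]
with $A$ acting through the sphere. For based bundles $E$ and $E'$, the first with closed fibres, we have
\begin{equation}\label{eq:product}
Z\big((E\#E')^\circ\big)=Z(E^\circ)\cdot Z(E'^\circ).
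\end{equation}

\subsection{Semisimplicity}

For $0\le k\le n-1$, the product of $S^k$ with the $(d-k)$-dimensional pair of pants makes $V(S^k\times S^{d-k-1})$ a commutative algebra. We call these the \emph{fusion algebras} of $Z$.

\begin{definition}\label{def:semisimple}
The theory $Z$ is \emph{semisimple} if its fusion algebras are semisimple for $0\le k\le n-1$.
\end{definition}

\begin{example}
Suppose that $\pi_0R=\kk$ and that each $Z(Y)$ is a finite sum of copies of $R$. Then $V$ is a field theory in Atiyah's sense, and we call $Z$ a \emph{family refinement} of $V$. Semisimplicity is a condition on $V$ alone. For $d=4$ it is the condition of~\cite{Reutter}, where it is verified (for $\kk$ algebraically closed) for invertible theories, unitary theories, once-extended linear theories, and the Crane--Yetter--Kauffman theories. It holds for unitary theories in every even dimension, by the same argument: the fusion algebras are then finite-dimensional $C^*$-algebras.
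\end{example}

Set $h_j=Z\big((S^j\times S^{d-j})^\circ\big)\in A_0$ and $h=h_n$. By a \emph{$k$-surgery} on a $d$-manifold $N$ we mean surgery along a framed sphere $\varphi\colon S^k\times D^{d-k}\to\operatorname{int}N$, and we write $N_\varphi$ for the result. If $\psi$ is a parallel copy of $\varphi$, with the parallel framing, then in $N_\varphi$ it is a standardly framed unknot: it bounds a parallel copy of the new disc $D^{k+1}$. Hence
\begin{equation}\label{eq:parallel}
(N_\varphi)_\psi\cong N_\varphi\#(S^{k+1}\times S^{d-k-1}).
\end{equation}

\begin{lemma}[cf.~\cite{Reutter,RSP}]\label{lem:invertible}
If $Z$ is semisimple, then $h_2,\dots,h_n$ are invertible in $A_0$.
\end{lemma}

\begin{proof}
Let $1\le k\le n-1$, and suppose that $ah_{k+1}=0$ with $a\in A_0$. Let $v=Z(D^{k+1}\times S^{d-k-1})$, an element of the $k$th fusion algebra. By \eqref{eq:parallel} for $N=S^k\times D^{d-k}$, we have $(a\cdot v)^2=a^2h_{k+1}\cdot v=0$. The fusion algebra is reduced, so $a\cdot v=0$. Gluing on $(S^k\times D^{d-k})^\circ$ sends $a\cdot v$ to $a$, so $a=0$. Thus multiplication by $h_{k+1}$ is injective on the finite-dimensional algebra $A_0$.
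\end{proof}

From now on $Z$ is semisimple. We use this only through Lemma~\ref{lem:invertible}, so all our results hold for any theory in which $h_2,\dots,h_n$ are invertible.

\begin{remark}\label{rem:polynomial}
As $A_0$ is finite dimensional, $h_j^{-1}$ is a polynomial in $h_j$ with coefficients in $\kk$. So for a based bundle $E$ and $2\le j\le n$, the element $h_j^{-g}\cdot Z(E^\circ)$ is a $\kk$-linear combination of the elements $Z\big((E\#l(S^j\times S^{d-j}))^\circ\big)$ with $l\ge0$. The same applies to $h_j^{-g}\cdot Z(N)$ for a connected manifold $N$ with non-empty boundary.
\end{remark}

\section{Reduction to Finite Type: Motivation}\label{sec:motivation}

This section is an informal guide to \S\ref{sec:reduction} in the case $d=4$. Nothing in it is used later.

Since $h$ is invertible, the classes $Z(E^\circ)$ are stable under connected sum with $S^2\times S^2$. When $\pi_1W$ is finite, the theorem of Galatius and Randal-Williams says that all stable rational classes are polynomials in the $\kappa$-classes. So we would like to make $\pi_1W$ finite. In a gauge theory with finite gauge group this costs nothing, because each gauge field factors through a finite quotient of $\pi_1W$. One expects every semisimple theory to behave like a finite gauge theory~\cite{LKW,JF}. We will not need to find a gauge group. Surgeries along many different loops in a handlebody give many vectors in a single finite-dimensional space, and the linear relations among them are enough to make the fundamental group finite.

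There are two difficulties in families. The first is that the surgeries need not be invariant under monodromy, and that a linear relation over a point need not persist over $B$. We apply the relation to a cylinder $Y\times[0,1]$, where it expresses the identity operator in terms of bordisms with finite fundamental group. These bordisms can be extended to bundles after a base change. The relation then fails only by a nilpotent operator, and this can be corrected by composing the bordisms with each other.

The second difficulty is that $E$ need not contain a bundle of hypersurfaces $Y$ which carries $\pi_1W$. We first construct a bundle of surfaces mapping onto $\pi_1W$, using stable moduli spaces in dimension two. We thicken it to dimension four, and then use stable moduli spaces in dimension four to replace $E$ by a bundle containing the thickening. In dimension $2n$ this construction passes through each of the dimensions $2,4,\dots,2n$ in turn.

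\section{Reduction to Finite Type: General Theory}\label{sec:reduction}

\subsection{Tangential Types and Surgery}\label{sec:surgery}

For a connected manifold $N$ of any dimension, let $F(N)$ be the homotopy fibre of the map $N\to BSO$ classifying the stable tangent bundle. It is a connected space. An $m$-connected map of manifolds over $BSO$ induces an $m$-connected map on $F$.

\begin{definition}[cf.~\cite{RSP}]
A connected manifold $N$ is \emph{$k$-finite} if $\pi_iF(N)$ is finite for $1\le i\le k$.
\end{definition}

Every connected manifold is $0$-finite. We recall some standard facts about surgery below the middle dimension~\cite[Chapter~1]{Wall}. Let $N$ be a connected $d$-manifold and $1\le k\le n-1$.
\begin{itemize}
\item A framed $k$-sphere $\varphi$ determines a class $[\varphi]\in\pi_kF(N)$, up to the action of the fundamental group. This class dies in the trace of the surgery.
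\item Let $\gamma\in\pi_kF(N)$. The image of $\gamma$ in $\pi_kN$ is represented by an embedded sphere, and any such sphere has a framing $\varphi$ with $[\varphi]=\gamma$.
\item Let $N'$ be obtained from $N$ by a sequence of surgeries on spheres of dimension between $k$ and $n-1$, with trace $T$. Then $N\to T$ is $k$-connected and $N'\to T$ is $n$-connected.
\end{itemize}
In the last situation $\pi_iF(N')\cong\pi_iF(T)$ for $i\le n-1$. So $\pi_iF(N')\cong\pi_iF(N)$ for $i<k$, and $\pi_kF(N')$ is a quotient of $\pi_kF(N)$. Connected sum with $S^{k+1}\times S^{d-k-1}$ is a $k$-surgery.

\subsection{Linear Relations Over a Point}\label{sec:point}

\begin{proposition}\label{prop:point}
Let $1\le k\le n-1$, and let $N$ be a $(k-1)$-finite $d$-manifold with non-empty boundary. Then $Z(N)\in V(\partial N)$ is a $\kk$-linear combination of vectors $Z(N_j)$, where each $N_j$ is $(n-1)$-finite and is obtained from $N$ by surgeries on spheres of dimension between $k$ and $n-1$.
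\end{proposition}

\begin{proof}
It suffices to find such a combination in which each $N_j$ is $k$-finite and is obtained by $k$-surgeries, as we can then repeat the argument with $k+1,\dots,n-1$.

The group $\Gamma=\pi_kF(N)$ is finitely generated. This is clear for $k=1$. For $k\ge2$ it follows from Serre's theorem, because $\pi_1N$ is finite. We write $\Gamma$ multiplicatively and choose generators $x_1,\dots,x_r$. Let $H$ be the boundary connected sum of $r+1$ copies of $S^k\times D^{d-k}$, and set
\[
\delta=\dim_\kk V(\partial H).
\]
Let $S\subset\Gamma$ be the finite set of elements of word length at most $\delta$. We fix $r$, and hence $\delta$, and argue by induction on $|S|$. Balls in the word metric grow strictly until they exhaust the group. So if $|S|\le\delta$ then $\Gamma$ is finite and there is nothing to prove. Otherwise choose distinct elements $\gamma_0,\dots,\gamma_\delta\in S$.

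Let $N^+=N\#(S^k\times S^{d-k})$, and let $y\in\pi_kF(N^+)$ be the class of $S^k\times\{\mathrm{pt}\}$ with its product framing. The inclusion $N^\circ\subset N^+$ gives a homomorphism $\Gamma\to\pi_kF(N^+)$. Represent $x_1,\dots,x_r$ by disjoint framed spheres in $N^\circ$, and join them to $S^k\times\{\mathrm{pt}\}$ by arcs. A regular neighbourhood of the result is a copy of $H$ in the interior of $N^+$. Taking band sums, we find for each $a\in\{0,\dots,\delta\}$ a framed sphere $\varphi_a$ in $H$ such that
\[
[\varphi_a]=y\gamma_a^{-1}
\]
and $\varphi_a$ meets $\{\mathrm{pt}\}\times S^{d-k}$ transversely in one point.

The manifold $N^+$ is the upper boundary of $N\times[0,1]$ with a $k$-handle attached, and the belt sphere of this handle is $\{\mathrm{pt}\}\times S^{d-k}$. The $(k+1)$-handle attached along $\varphi_a$ cancels it. Therefore
\begin{equation}\label{eq:cancel}
N^+_{\varphi_a}\cong N
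\end{equation}
relative to the boundary, and the composite $\Gamma\to\pi_kF(N^+)\to\pi_kF(N^+_{\varphi_a})$ is an isomorphism.

The $\delta+1$ vectors $Z(H_{\varphi_a})\in V(\partial H)$ are linearly dependent. After renumbering we have
\begin{equation}\label{eq:dependent}
Z(H_{\varphi_0})=\sum_{a=1}^{\delta}\lambda_aZ(H_{\varphi_a}),\qquad\lambda_a\in\kk.
\end{equation}
Take a parallel copy of $\varphi_0$ and push it off the $k$-dimensional spine of $H$, and then out of $H$. Call the result $\psi$. Since $(k+1)+k<d$, this isotopy can be chosen to miss $\varphi_0$. Let $N_a$ be the result of surgery on $N^+$ along both $\varphi_a$ and $\psi$. Gluing $(N^+\setminus\operatorname{int}H)_\psi$ to \eqref{eq:dependent} gives $Z(N_0)=\sum_{a\ge1}\lambda_aZ(N_a)$. By \eqref{eq:parallel} and \eqref{eq:cancel} we have $N_0\cong N\#(S^{k+1}\times S^{d-k-1})$, and so
\[
Z(N)=\sum_{a=1}^{\delta}\lambda_a\,h_{k+1}^{-1}\cdot Z(N_a).
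\]

By \eqref{eq:cancel}, $N_a$ is obtained from $N$ by one $k$-surgery, so it is $(k-1)$-finite. The group $\pi_kF(N_a)$ is a quotient of $\Gamma$ in which $\gamma_a=y=\gamma_0$. For $a\ge1$ the image of $S$ in this quotient therefore has fewer elements than $S$. The same is true after connected sum with copies of $S^{k+1}\times S^{d-k-1}$. Now apply Remark~\ref{rem:polynomial} and the induction hypothesis, using the images of $x_1,\dots,x_r$ as generators.
\end{proof}

\subsection{Stable Moduli Spaces}

A \emph{background} is a connected pointed space $X$, equivalent to a CW complex with finite $n$-skeleton, together with an oriented stable vector bundle $\xi$ trivialized at the base point. An \emph{$X$-manifold} is a manifold $M$ with a map $\ell\colon M\to X$ and an orientation-preserving stable isomorphism $TM\cong\ell^*\xi$. Stably framed manifolds are $X$-manifolds via the base point. An $X$-manifold is \emph{based} if we are given a disc in its interior on which the $X$-structure is that of the standard framing.

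Let $1\le m\le n$. On $2m$-manifolds, an $X$-structure is a tangential structure in the sense of~\cite{GMTW,GRW} for the homotopy pullback
\[
\theta\colon X\times_{BO}BO(2m)\to BO(2m).
\]
The projection from this pullback to $X$ is $2m$-connected, so a map to the pullback is $m$-connected exactly when the map to $X$ is.

Let $P$ be a closed $X$-manifold of dimension $2m-1$. Write $\cP(P)$ for the space of paths from $\varnothing$ to $P$ in the classifying space of the cobordism category of $X$-manifolds. An $X$-manifold $M$ with boundary $P$ determines a point $\alpha(M)\in\cP(P)$. We use the following properties.
\begin{itemize}
\item There is an equivalence $\cP(\varnothing)\simeq\Omega^\infty MT\theta$, under which $\alpha$ is the Pontryagin--Thom map~\cite{GMTW}. If $\cP(P)$ is non-empty, it is a torsor for $\cP(\varnothing)$. We write the action additively.
\item Let $N$ be an $X$-manifold with boundary $Y$. Gluing on $N$ is composition with a morphism $P\sqcup-Y\to P$, so it is covered by an equivalence $\cP(P\sqcup-Y)\to\cP(P)$.
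\item Give $S^m\times S^m$ the product of the standard stable framings. Connected sum with it, inside the disc of a based $X$-manifold, changes $\alpha$ by a fixed element $\sigma\in\cP(\varnothing)$.
\end{itemize}

Let $\cN(P)$ be the moduli space of based $X$-manifolds $M$ of dimension $2m$ with boundary $P$ for which $M\to X$ is $m$-connected. Let $\cN_\infty(P)$ be the mapping telescope of the self-map $M\mapsto M\#(S^m\times S^m)$ of $\cN(P)$. The maps $\alpha-g\sigma$ on the $g$th stage of the telescope define a map $\alpha_\infty\colon\cN_\infty(P)\to\cP(P)$.

\begin{theorem}[{Galatius--Randal-Williams~\cite[Theorem~1.5]{GRW}}]\label{thm:GRW}
If $\cN(P)$ is non-empty, then $\alpha_\infty$ has acyclic homotopy fibres.
\end{theorem}

In the notation of~\cite{GRW}, our $\cN(P)$ is $\mathcal N^\theta_m(P\sqcup-S^{2m-1})$, and we stabilize at the sphere. The theorem holds in every even dimension $2m\ge2$, including $2$ and $4$, and with no condition on $\pi_1X$. If $P$ bounds some $X$-manifold, then $\cN(P)$ is non-empty by surgery below the middle dimension~\cite[Chapter~1]{Wall}.

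These constructions are natural in $X$ and $P$, so they can be carried out fibrewise over a base $B$. We need two cases. In the first, $X$ is fixed and $P\to B$ is a bundle of $X$-manifolds. In the second, the background varies as well: we take a based bundle $E\to B$ and let $X_b=E_b$, with its tangent bundle and with the centre of the disc as base point. We then speak of \emph{bundles of $E$-manifolds}. In both cases $\cN_\infty(P)$ and $\cP(P)$ become fibrations over $B$. The element $\sigma$ is defined fibrewise, as it comes from stably framed manifolds. The map $\alpha_\infty$ of total spaces has the same homotopy fibres as the maps of fibres.

\begin{lemma}[lifting]\label{lem:lifting}
In either case, suppose that the fibre of $P$ bounds, and let $s$ be a section of $\cP(P)\to B$. After a base change there are an integer $g\ge0$ and a bundle $M\to B$ with boundary $P$, whose fibres lie in $\cN(P_b)$, such that $\alpha(M)\simeq s+g\sigma$ as sections.

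Suppose that $M_0\in\cN(P_{b_0})$ is given, and that $\alpha(M_0)$ lies in the same component of $\cP(P_{b_0})$ as $s(b_0)$. Then we may take the fibre of $M$ to be $M_0\#g(S^m\times S^m)$.
\end{lemma}

\begin{proof}
Let $T$ be the homotopy pullback of $\alpha_\infty$ along $s$. By Theorem~\ref{thm:GRW}, $T\to B$ has acyclic homotopy fibres. Choose a base point of $T$ over $b_0$; if $M_0$ is given, take it to be $M_0$, in the zeroth stage of the telescope, together with a path from $\alpha(M_0)$ to $s(b_0)$. Some base change $B'\to B$ factors through $T$. As $B'$ is compact, the resulting map to $\cN_\infty(P)$ can be pushed into the $g$th stage for some $g$. This map classifies $M$.
\end{proof}

\subsection{Linear Relations in Families}

Let $Y\to B$ be a bundle of closed connected $(d-1)$-manifolds, with fibre $Y_0$. Let $K$ be a bundle of bordisms from $Y$ to $Y$. If a bundle $E$ contains $Y\times[0,1]$ in its interior, write $E[K]$ for the result of replacing $Y\times[0,1]$ by $K$.

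\begin{definition}
The bundle $K$ is \emph{neutral} if it has connected fibres, its interior contains a trivial bundle of $d$-discs, and $\kappa(E[K])=\kappa(E)$ for every $E$ as above with trivialized boundary, also after any base change.
\end{definition}

A composite of neutral bundles is neutral. So is the connected sum of a neutral bundle with $S^n\times S^n$.

\begin{lemma}\label{lem:spread}
Let $N$ be an $(n-1)$-finite manifold obtained from $Y_0\times[0,1]$ by surgeries on spheres of dimension between $1$ and $n-1$. After a base change there is a neutral bundle of bordisms from $Y$ to $Y$ with fibre $N\#g(S^n\times S^n)$, for some $g\ge0$.
\end{lemma}

\begin{proof}
Let $T$ be the trace of the surgeries. Factor $T\to BSO$ as an $n$-connected map $T\to X$ followed by a fibration $X\to BSO$ whose fibre $\Phi$ has $\pi_i\Phi=0$ for $i\ge n$. For $i\le n-1$ we have $\pi_i\Phi\cong\pi_iF(T)\cong\pi_iF(N)$, so $\Phi$ is $\pi$-finite. The manifolds $Y_0\times[0,1]$ and $N$ inherit $X$-structures from $T$, and we may take these to agree on the boundary. The map $N\to X$ is $n$-connected. After a homotopy of its $X$-structure, $N$ is based.

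The space of $X$-structures on $Y_b\times[0,1]$ is the space of sections of a fibration with fibre $\Phi$ over a finite complex, so it is $\pi$-finite. These spaces form a fibration over $B$. By \S\ref{sec:bundles}, after a base change $Y\times[0,1]$ is a bundle of $X$-manifolds with the given structure on the fibre.

Choose $\tau\in\cP(\varnothing)$ such that $\alpha(Y_0\times[0,1])+\tau$ lies in the same component as $\alpha(N)$. Since $X$ is fixed, $s=\alpha(Y\times[0,1])+\tau$ is a section. Lemma~\ref{lem:lifting} with $M_0=N$ gives a bundle $K$ with the required fibre, containing a trivial bundle of discs, such that
\[
\alpha(K)\simeq\alpha(Y\times[0,1])+\tau+g\sigma .
\]
Now forget the $X$-structures, and glue on the rest of $E$, closed up by a constant manifold. We see that the Pontryagin--Thom maps $B\to\Omega^\infty MTSO(d)$ of $E[K]$ and $E$ differ by a constant. Hence $\kappa(E[K])=\kappa(E)$.
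\end{proof}

\begin{proposition}\label{prop:identity}
Let $1\le k\le n-1$, and suppose that $Y_0$ is $(k-1)$-finite. After a base change there are finitely many neutral bundles $K_j$ of bordisms from $Y$ to $Y$, and scalars $\lambda_j\in\kk$, such that
\begin{equation}\label{eq:identity}
\id=\sum_j\lambda_jZ(K_j)\quad\text{in }\pi_0\Gamma(B;\End Z(Y)).
\end{equation}
The fibre of each $K_j$ is obtained from $Y_0\times[0,1]$ by surgeries on spheres of dimension between $k$ and $n-1$, whose trace $T_j$ has the property that $\pi_kF(Y_0)\to\pi_kF(T_j)$ has finite image.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:point}, the identity $Z(Y_0\times[0,1])$ is a linear combination of the operators of finitely many $(n-1)$-finite bordisms, each obtained by surgeries of dimension between $k$ and $n-1$. Apply Lemma~\ref{lem:spread} to each of them in turn. This multiplies each operator by a power of $h$, which we undo using Remark~\ref{rem:polynomial}. Connected sum with $S^n\times S^n$ is an $(n-1)$-surgery and preserves $(n-1)$-finiteness. We obtain neutral bundles $L_i$, whose fibres are $(n-1)$-finite and are obtained by surgeries in the same range, and scalars $\mu_i$, such that the element
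\[
t=\sum_i\mu_iZ(L_i)
\]
restricts to the identity at $b_0$.

By Lemma~\ref{lem:nilpotent}, $(\id-t)^r=0$ for some $r\ge1$. Expanding this gives \eqref{eq:identity}, where each $K_j$ is a composite of one or more of the $L_i$. The trace $T_j$ contains the trace $T$ belonging to the first factor of this composite, and $Y_0\to T_j$ factors through $T$. The group $\pi_kF(T)$ is finite by \S\ref{sec:surgery}.
\end{proof}

\subsection{Finding a Bundle of Hypersurfaces}

Let $E\to B$ be a based bundle with boundary $P$ and fibre $W$. In this subsection all connectivity statements are meant fibrewise.

\begin{lemma}\label{lem:skeleton}
After a base change there is a bundle $N\to B$ of $d$-dimensional $E$-manifolds such that $N\to E$ is $(n-1)$-connected and $\partial N\to N$ is $n$-connected.
\end{lemma}

\begin{proof}
We construct bundles $L_m$ of $2m$-dimensional $E$-manifolds, for $0\le m\le n-1$, such that $L_m\to E$ is $m$-connected and the pair $(L_m,\partial L_m)$ is $(m-1)$-connected. Let $L_0$ be the section given by the centre of the disc.

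Given $L_{m-1}$, with $1\le m\le n$, set $N_m=L_{m-1}\times D^2$, with corners smoothed. The pair $(N_m,\partial N_m)$ is the product of $(L_{m-1},\partial L_{m-1})$ and $(D^2,S^1)$. Up to homotopy its relative cells have dimension at least $(m-1)+2$, so it is $m$-connected. The map $N_m\to E$ is $(m-1)$-connected. If $m=n$ we take $N=N_n$.

If $m<n$, apply Lemma~\ref{lem:lifting} in dimension $2m$ to the section $\alpha(N_m)$ of $\cP(\partial N_m)$. After a base change we get a bundle $L_m$ with $\partial L_m=\partial N_m$ such that $L_m\to E$ is $m$-connected. The composite $\partial L_m\to L_m\to E$ is $(m-1)$-connected, so $\partial L_m\to L_m$ is $(m-1)$-connected too.
\end{proof}

\begin{proposition}\label{prop:insert}
After a base change there are a based bundle $E'$ with boundary $P$, an integer $g\ge0$, and a bundle $Y$ of closed connected $(d-1)$-manifolds with $Y\times[0,1]\subset\operatorname{int}E'^\circ$, such that:
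\begin{enumerate}
\item $Z(E'^\circ)=h^g\cdot Z(E^\circ)$ and $\kappa(E')=\kappa(E)$;
\item the fibre $W'$ of $E'$ has an $n$-connected map to $W$ over $BSO$;
\item the inclusion $Y_0\to W'$ is $(n-1)$-connected.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $N$ as in Lemma~\ref{lem:skeleton}, and let $Y=\partial N$. The identity map, deformed so as to be standard on the disc, makes $E$ a bundle of based $E$-manifolds. Gluing on $N$ is a fibrewise equivalence $\cP(P\sqcup-Y)\to\cP(P)$, so there is a section $s$ of the source whose image is homotopic to $\alpha(E)$. The fibre of $P\sqcup-Y$ bounds. By Lemma~\ref{lem:lifting}, after a base change there is a bundle $M$ of based $E$-manifolds with boundary $P\sqcup-Y$ such that $M\to E$ is $n$-connected and $\alpha(M)\simeq s+g\sigma$. Set $E'=M\cup_YN$. Then
\begin{equation}\label{eq:samealpha}
\alpha(E')\simeq\alpha(E)+g\sigma .
\end{equation}
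Since $Y\to N$ is $n$-connected, so is $M\to E'$, and hence so is $E'\to E$. This proves (2). The composite $Y\to E'\to E$ is $(n-1)$-connected, and (3) follows.

The bundles $E$ and $E'$ define two maps from $B$ to the total space of $\cN_\infty(P)$, landing in the zeroth and $g$th stages respectively. By \eqref{eq:samealpha} these maps become homotopic after composing with $\alpha_\infty$, which is a homology isomorphism. So they induce the same map on homology. Let $U$ be the universal bundle over $\cN(P)$. By \eqref{eq:product}, the classes $h^{-l}\cdot Z(U^\circ)$ on the $l$th stages are compatible, and so define a linear map $H_*(\cN_\infty(P))\to M(P)$. By \eqref{eq:additive}, the classes $\kappa_x(U)$ are compatible as well. Pulling back along the two maps gives (1).
\end{proof}

\subsection{The Reduction Theorem}

\begin{theorem}\label{thm:reduction}
Let $E$ be a based bundle with boundary $P$. After a base change there are finitely many based bundles $E_j$ with boundary $P$ and $(n-1)$-finite fibres, and scalars $\lambda_j\in\kk$, such that
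\[
Z(E^\circ)=\sum_j\lambda_jZ(E_j^\circ),\qquad\kappa(E_j)=\kappa(E).
\]
\end{theorem}

\begin{proof}
Let $1\le k\le n-1$, and suppose that the fibre $W$ of $E$ is $(k-1)$-finite. We find such an expression in which the fibres are $k$-finite. The theorem follows by doing this for $k=1,\dots,n-1$ in turn.

Take $E'$ and $Y$ as in Proposition~\ref{prop:insert}. By (2) and (3) there, $W'$ and $Y_0$ are $(k-1)$-finite and $\pi_kF(Y_0)\to\pi_kF(W')$ is surjective. Apply Proposition~\ref{prop:identity} to $Y$, and set $E_j=E'[K_j]$. Then $\kappa(E_j)=\kappa(E)$, and gluing the rest of $E'^\circ$ to \eqref{eq:identity} gives
\[
Z(E^\circ)=h^{-g}\cdot Z(E'^\circ)=\sum_j\lambda_j\,h^{-g}\cdot Z(E_j^\circ).
\]

The fibre $W_j$ of $E_j$ is obtained from $W'$ by surgeries of dimension between $k$ and $n-1$, so it is $(k-1)$-finite. Let $T$ be the trace of these surgeries. The composite
\[
\pi_kF(Y_0)\longrightarrow\pi_kF(W')\longrightarrow\pi_kF(T)\cong\pi_kF(W_j)
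\]
is surjective. It also factors through $\pi_kF(T_j)$, so it has finite image. Thus $W_j$ is $k$-finite. Finally we remove the factor $h^{-g}$ by Remark~\ref{rem:polynomial}. Connected sum with $S^n\times S^n$ preserves both $k$-finiteness and the $\kappa$-classes.
\end{proof}

\section{The Exponential Formula}\label{sec:formula}

\subsection{Fibres of Finite Type}

\begin{proposition}\label{prop:finite}
Let $W$ be an $(n-1)$-finite $d$-manifold with boundary $P$ and a chosen disc.
\begin{enumerate}
\item There is an element $f_W\in\Lambda\langle M(P)\rangle$ with $\epsilon(f_W)=Z(W^\circ)$ such that $Z(E^\circ)=h^g\cdot f_W(E)$ for every $g\ge0$ and every based bundle $E$ with fibre $W\#g(S^n\times S^n)$.
\item For each $q$ there is such a bundle $E\to B$, for some $g$, for which evaluation $\Lambda\to H^*(B)$ is injective in degrees at most $q$.
\end{enumerate}
\end{proposition}

\begin{proof}
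Factor $W\to BSO$ as an $n$-connected map $W\to X$ followed by a fibration whose fibre $\Phi$ has $\pi_i\Phi=0$ for $i\ge n$. Then $\Phi$ is connected and $\pi$-finite, and we may regard $W$ as a point of $\cN(P)$. Let $\mathcal C$ be the component of $\cN_\infty(P)$ which contains this point in the zeroth stage.

The map $X\times_{BO}BO(d)\to BSO(d)$ has homotopy fibre $\Phi$, so it is a rational homology isomorphism. By the Thom isomorphism, $MT\theta\to MTSO(d)$ is a rational equivalence. The cohomology of a component of $\Omega^\infty MTSO(d)$ is $\Lambda$. So Theorem~\ref{thm:GRW} shows that the $\kappa$-classes give an isomorphism $\Lambda\cong H^*(\mathcal C)$. As in the proof of Proposition~\ref{prop:insert}, the classes $h^{-l}\cdot Z(U^\circ)$ define a linear map $H_*(\mathcal C)\to M(P)$ of degree zero. This is the same as an element $f_W\in\Lambda\langle M(P)\rangle$.

Let $E$ be as in (1). The space of $X$-structures on a fibre, fixed on the boundary and on the disc, is $\pi$-finite. So after a base change the $X$-structure of $W\#g(S^n\times S^n)$ extends to $E$. Then $E$ is pulled back from the $g$th stage of $\mathcal C$, which proves (1). For (2), choose a pointed map from a base to $\mathcal C$ which is surjective on homology in degrees at most $q$, and push it into a finite stage of the telescope.
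\end{proof}

\begin{corollary}\label{cor:tautological}
For every based bundle $E$ with boundary $P$ there is an element $G\in\Lambda\langle M(P)\rangle$ such that $Z(E^\circ)=G(E)$.
\end{corollary}

\begin{proof}
Take $G=\sum_j\lambda_jf_{W_j}$, where $W_j$ is the fibre of the bundle $E_j$ in Theorem~\ref{thm:reduction}. The identity holds after a base change, and hence over $B$.
\end{proof}

\subsection{Bundles with Trivialized Boundary}

\begin{theorem}\label{thm:main}
There is a unique $c\in\prod_{i>0}H^{d+i}(BSO(d))\otimes A_i$ such that
\begin{equation}\label{eq:main}
Z(E^\circ)=\exp\big(\kappa_c(E)\big)\cdot Z(W^\circ)
\end{equation}
for every based bundle $E$, where $W$ is the fibre of $E$. The element $c$ is already determined by the bundles with closed fibres.
\end{theorem}

\begin{proof}
Let $W$ and $W'$ be $(n-1)$-finite, with $W$ closed and $\partial W'=P$. Write $w=Z(W^\circ)$ and $w'=Z(W'^\circ)$. Fix $q$, and choose bundles $E\to B$ and $E'\to B'$ for $W$ and $W'$ as in Proposition~\ref{prop:finite}(2). Form $E\#E'$ over $B\times B'$. Its fibre is in general not $(n-1)$-finite, but Corollary~\ref{cor:tautological} applies to it. Combine that corollary with \eqref{eq:additive} and \eqref{eq:product}, and divide by a power of $h$. Since $\Lambda\otimes\Lambda\to H^*(B\times B')$ is injective in degrees at most $q$, we find $G\in\Lambda\langle M(P)\rangle$ such that
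\[
f_W\otimes f_{W'}=\Delta G\qquad\text{in degrees at most }q.
\]
Here the coefficients on the left are multiplied using the action of $A$ on $M(P)$. Applying the counit to either factor shows that $G=w\cdot f_{W'}=f_W\cdot w'$ in degrees at most $q$. As $q$ is arbitrary,
\begin{equation}\label{eq:hopf}
w\cdot f_{W'}=f_W\cdot w',\qquad f_W\otimes f_{W'}=\Delta(f_W\cdot w').
\end{equation}

Proposition~\ref{prop:point}, for $N=D^d$ and $k=1$, gives closed $(n-1)$-finite manifolds $W_j$ and scalars $\mu_j$ such that $\sum_j\mu_jZ(W_j^\circ)=1$ in $A_0$. Set
\[
f=\sum_j\mu_jf_{W_j}\in\Lambda\langle A\rangle,
\]
so that $\epsilon(f)=1$. Put $W=W_j$ in \eqref{eq:hopf}, multiply by $\mu_j$, and sum over $j$. This gives
\begin{equation}\label{eq:universal}
f_{W'}=f\cdot w',\qquad f\otimes f_{W'}=\Delta(f\cdot w').
\end{equation}
Summing in the same way over $W'=W_j$ gives $\Delta f=f\otimes f$. The algebra $\Lambda\langle A\rangle$ is complete for the degree filtration, and it is commutative because $\Lambda$ is even. So $\log f$ is defined, and it is primitive. In characteristic zero the primitive elements of $\Lambda$ are the linear combinations of the generators. Hence $f=\exp\kappa_c$ for some $c$ as in the statement.

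By \eqref{eq:universal} and Proposition~\ref{prop:finite}(1), formula \eqref{eq:main} holds for all based bundles with $(n-1)$-finite fibre. Let $E$ now be an arbitrary based bundle. Theorem~\ref{thm:reduction} shows that $Z(E^\circ)=\exp(\kappa_c(E))\cdot v$ for some $v\in M(P)_0$, after a base change and hence over $B$. Restricting to $b_0$ shows that $v$ is the value of $Z$ on the fibre of $E^\circ$.

Suppose that $c'$ also satisfies \eqref{eq:main} for closed fibres. By Proposition~\ref{prop:finite}(2) and the invertibility of $h$, we have $(\exp\kappa_c-\exp\kappa_{c'})\cdot Z(W_j^\circ)=0$ for each $j$. Multiplying by $\mu_j$ and summing gives $c=c'$.
\end{proof}

\begin{corollary}\label{cor:boundary}
If $E$ has connected fibre $W$ and non-empty trivialized boundary, then $Z(E)=\exp(\kappa_c(E))\cdot Z(W)$.
\end{corollary}

\begin{proof}
A collar of the boundary contains a trivial bundle of discs, so $E$ is based. Glue the disc back in on both sides of \eqref{eq:main}. This sends $a\cdot Z(W^\circ)$ to $a\cdot Z(W)$ for every $a\in A$.
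\end{proof}

Conversely, \eqref{eq:main} is Corollary~\ref{cor:boundary} for the bundle $E^\circ$. This proves Theorem~\ref{thm:intro}.

\subsection{Bundles of Closed Manifolds}

\begin{theorem}\label{thm:closed}
Let $\pi\colon E\to B$ be a bundle with closed connected fibre $W$. The identity
\begin{equation}\label{eq:closed}
Z(E)=\tr\big(\exp(\kappa_c(E))\cdot Z(W^\circ)\big)
\end{equation}
holds after pulling back along $\pi$. If $E$ has a section or $\chi(W)\ne0$, then it holds over $B$.
\end{theorem}

\begin{proof}
Suppose first that $E$ has a section. Its normal bundle need not be trivial, so $E$ need not be based. Let $Y$ be the sphere bundle of a tubular neighbourhood of the section. Apply Proposition~\ref{prop:identity} to $Y$ with $k=1$, and set $E_j=E[K_j]$, with fibre $W_j$. Each $E_j$ is based, because $K_j$ contains a trivial bundle of discs, and $\kappa(E_j)=\kappa(E)$. By \eqref{eq:identity} and Theorem~\ref{thm:main}, after a base change
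\[
Z(E)=\sum_j\lambda_jZ(E_j)=\tr\Big(\exp(\kappa_c(E))\cdot\sum_j\lambda_jZ(W_j^\circ)\Big).
\]
As $W_j$ is connected, $Z(W_j^\circ)$ does not depend on which disc is removed. So we may compute it using a disc away from $Y_0\times[0,1]$. Then \eqref{eq:identity} at $b_0$ gives $\sum_j\lambda_jZ(W_j^\circ)=Z(W^\circ)$, which proves \eqref{eq:closed}.

In general $E$ has the homotopy type of a finite complex, and $\pi^*E$ has a section. This gives the first statement. If $\chi(W)\ne0$ then $\pi^*$ is injective, since $\pi_!(e(T_\pi)\cup\pi^*a)=\chi(W)\,a$.
\end{proof}

\begin{example}
Let $d=4$ and $A=\pi_*R$. Since $H^*(BSO(4))=\kk[p_1,e]$, formula \eqref{eq:closed} becomes
\[
Z(E)=Z(W)\exp\Big(\sum_{a+b\ge2}c_{ab}\,\kappa_{p_1^ae^b}(E)\Big),\qquad c_{ab}\in\pi_{4(a+b-1)}R.
\]
In particular $Z(E)$ vanishes in degrees not divisible by four, and it vanishes identically when $Z(W)=0$.
\end{example}

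\subsection{Realization}

\begin{proposition}\label{prop:realize}
Suppose that $\pi_0R=\kk$. Let $V$ be a semisimple $d$-dimensional field theory with values in $\kk$-vector spaces such that $V(S^{d-1})=\kk$, and let $c\in\prod_{i>0}H^{d+i}(BSO(d))\otimes\pi_iR$. Then $V$ has a family refinement whose series in Theorem~\ref{thm:main} is $c$.
\end{proposition}

\begin{proof}
By the Thom isomorphism, $c$ defines a map of spectra $MTSO(d)\to\tau_{\ge1}R$. As $R$ is rational, the exponential gives an equivalence $\tau_{\ge1}R\simeq\tau_{\ge1}\mathrm{gl}_1R$~\cite{Rezk}. We obtain a map
\[
\Sigma MTSO(d)\longrightarrow\Sigma\tau_{\ge1}\mathrm{gl}_1R\longrightarrow\mathrm{pic}(R),
\]
and hence an invertible family field theory $I_c$~\cite{GMTW,SP}. It satisfies $I_c(E)=\exp\kappa_c(E)$ on bundles of closed manifolds. It is trivial on homotopy categories, because the middle spectrum is $1$-connected. So $Z=V\otimes_\kk I_c$ is a family refinement of $V$ with $A=\pi_*R$, and $Z(E)=V(W)\exp\kappa_c(E)$ for closed fibres. The map $\tr$ is multiplication by $V(S^d)\ne0$. So \eqref{eq:main} holds with this $c$ for closed fibres, and the uniqueness in Theorem~\ref{thm:main} completes the proof.
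\end{proof}

\begin{remark}
We do not know whether \eqref{eq:closed} holds over $B$ when $\chi(W)=0$ and there is no section. Our results determine the classes $Z(E)$, but they do not classify the functor $Z$ up to equivalence. The method relies on Theorem~\ref{thm:GRW} and gives nothing in odd dimensions.
\end{remark}

\section{Field Theories and Exotic Families}\label{sec:exotic}

The ring $H^*(BSO(d))$ is generated by the Euler class and the Pontryagin classes, and rationally these are defined for topological $\mathbb R^d$-bundles. Hence the classes $\kappa_x(E)$ depend only on the underlying oriented topological bundle of $E$~\cite{ERW}.

\begin{theorem}\label{thm:topological}
Let $E$ and $E'$ be bundles over $B$ with closed connected fibres $W$ and $W'$, and suppose that there is an orientation-preserving fibrewise homeomorphism $E\to E'$. Suppose that $E$ has a section or $\chi(W)\ne0$. If $d=4$, or if $W$ and $W'$ are diffeomorphic as oriented manifolds, then $Z(E)=Z(E')$.
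\end{theorem}

\begin{proof}
We have $\kappa(E)=\kappa(E')$, so by Theorem~\ref{thm:closed} it suffices to show that $Z(W^\circ)=Z(W'^\circ)$. This is clear if $W\cong W'$. For $d=4$ we argue as in~\cite{Reutter}. Gompf~\cite{Gompf} proved that homeomorphic closed oriented smooth $4$-manifolds become diffeomorphic after connected sum with $g$ copies of $S^2\times S^2$, for some $g$. Thus $h^gZ(W^\circ)=h^gZ(W'^\circ)$, and $h$ is invertible.
\end{proof}

\begin{corollary}\label{cor:discs}
Let $E$ be a bundle with connected fibre $W$ and non-empty trivialized boundary, which is topologically trivial relative to the boundary. Then $Z(E)=Z(W)$. In particular the class defined by $Z$ on $B\Diff_\partial(D^d)$ vanishes in positive degrees.
\end{corollary}

\begin{proof}
The $\kappa$-classes of $E$ vanish, so the first statement follows from Corollary~\ref{cor:boundary}. By the Alexander trick, every disc bundle with trivialized boundary is topologically trivial relative to the boundary. Every homology class of $B\Diff_\partial(D^d)$ is carried by a base, and the second statement follows.
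\end{proof}

Watanabe~\cite{Watanabe} showed that Kontsevich's characteristic classes are non-zero on $B\Diff_\partial(D^4)$. By Corollary~\ref{cor:discs}, no semisimple family field theory produces these classes.

\end{document}
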